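\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\co{\colon\thinspace}
\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\hM}{\widehat{M}}
\newcommand{\tM}{\widetilde{M}}
\newcommand{\tN}{\widetilde{N}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\begin{document}

\title[Positive loops and contact spheres]{Positive loops and contact spheres
on universally tight manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A closed, universally tight contact $3$-manifold is shown to be orderable in
the sense of Eliashberg and Polterovich, unless it is $S^3$ or a connected
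sum of copies of $S^1\times S^2$. The proof turns a contractible positive
loop into a sweep-out by small pieces of holomorphic spheres, and gives an
orderability criterion in all dimensions. We also show that every contact
sphere on a closed $3$-manifold generates a positive loop, and we determine
the prime, non-hyperbolic $3$-manifolds that carry a universally tight
contact sphere.
\end{abstract}

\maketitle

\section{Introduction}
This paper settles the orderability problem for closed, universally tight
contact $3$-manifolds, and relates that problem to contact spheres.

Geiges and Gonzalo~\cite{gego08} proved that the hyperk\"ahler metric of a
taut contact sphere on a closed $3$-manifold is flat, and that the manifold
is a left-quotient of $\SU(2)$. In~\cite{gego10} they showed that flatness
is lost when compactness is weakened to slice-completeness. Their rigidity
argument is Riemannian and depends on tautness, so one wonders what contact
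topology alone has to say. It turns out that any contact sphere on a closed
$3$-manifold, taut or not, generates a positive loop of contactomorphisms.

The basic question about such loops was posed by Eliashberg and
Polterovich~\cite{elpo00}: which contact manifolds are {\em orderable},
i.e.\ admit no contractible positive loop? Orderability is known for the
standard projective and lens spaces \cite{give90,gkps21}, for hypertight
manifolds~\cite{afm15}, and for boundaries of Liouville domains with
non-zero symplectic homology~\cite{ccd19}. It fails for the tight
$3$-sphere~\cite{ekp06}, for the tight connected sums of copies of
$S^1\times S^2$~\cite{hesh24}, and for one overtwisted
$3$-sphere~\cite{hedi26}. Our main result (Theorem~\ref{thm:main}) is that
{\em a closed, universally tight contact $3$-manifold is orderable if and
only if its fundamental group is not free}, the trivial group being counted
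as free. Nothing is assumed about Reeb orbits or about fillings of the
manifold.

In Section~\ref{section:connections} we express positive loops and contact
spheres as connections over~$S^2$. Section~\ref{section:sections} contains
estimates for the holomorphic sections of such a connection, from which we
build a sweep-out in Section~\ref{section:sweep}. In
Section~\ref{section:order} this sweep-out is played off against the
topology of the manifold, first in arbitrary dimension
(Theorem~\ref{thm:large}) and then in dimension three. We return to contact
spheres in Section~\ref{section:spheres} and show that the only closed,
prime, non-hyperbolic $3$-manifolds with a universally tight contact sphere
are $S^1\times S^2$ and the left-quotients of $\SU(2)$. For contact spheres,
in contrast with orderability, the hyperbolic case is left open.

\section{Connections over the $2$-sphere}
\label{section:connections}
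Let $(M,\xi=\ker\alpha)$ be a closed, connected, cooriented contact
manifold. Its symplectisation is $\R_t\times M$ with $\lambda=e^t\alpha$ and
$\omega=d\lambda$. We identify contactomorphisms with their lifts to the
symplectisation, which preserve~$\lambda$. Hamiltonian vector fields are
defined by $\omega(X_H,\cdot)=-dH$. A contact isotopy $\phi_\theta$ is
generated by $H_\theta=\lambda(\dot\phi_\theta\circ\phi_\theta^{-1})$.

\begin{defn}
The isotopy is {\bf positive} if $H_\theta>0$. The manifold is
{\bf orderable} if no positive loop is contractible in the contactomorphism
group.
\end{defn}

Now let $(W,\omega=d\lambda)$ be any exact symplectic manifold. A
{\bf connection} is a $1$-form $K$ on $S^2$ with values in $C^\infty(W)$. In
a holomorphic coordinate $x+iy$ we write $K=K_1\,dx+K_2\,dy$ and
$X_K=X_{K_1}dx+X_{K_2}dy$. Set $\Omega=d(\lambda-K)$ on $S^2\times W$. The
{\bf horizontal} vectors $\partial_x+X_{K_1}$ and $\partial_y+X_{K_2}$ are
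$\Omega$-orthogonal to $TW$, and the {\bf curvature} is
\[ R_K=\Omega(\partial_x+X_{K_1},\partial_y+X_{K_2})\,dx\wedge dy.\]
For a map $u\co S^2\to W$ with graph $\tilde u$, put $v=du-X_K$. Then
\begin{equation}
\label{eqn:graph}
\tilde u^*\Omega=\omega(v_x,v_y)\,dx\wedge dy+R_K(u).
\end{equation}
The correspondence between loops and curvature in the next lemma is well
known, cf.\ \cite{polt96,elpo00}.

\begin{lem}
\label{lem:connection}
If $(M,\xi)$ is not orderable, then $\R\times M$ has a connection
$K=e^t\kappa$, with $\kappa$ independent of~$t$, whose curvature is
non-negative everywhere and positive over a compact annulus $A\subset S^2$.
\end{lem}

\begin{proof}
Let $\Phi_z$, $|z|\leq1$, be a smooth family of contactomorphisms that
equals a positive loop $\phi_\theta$ for $z=re^{i\theta}$ with $r$ near~$1$.
On the unit disc set $K=\lambda(d_z\Phi\circ\Phi^{-1})$. The maps
$z\mapsto\Phi_z(w)$ have $v=0$, and $\lambda-K$ vanishes on their graphs, so
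$R_K=0$ there by~(\ref{eqn:graph}). For $r\geq1$ set
$K=b(r)H_\theta\,d\theta$, where $b$ decreases from $1$ near $r=1$ to $0$
near $r=\infty$. Here $R_K=-b'(r)H_\theta\,dr\wedge d\theta$.
\end{proof}

Following Geiges and Gonzalo, we call three $1$-forms on a $3$-manifold a
{\bf contact sphere} if $\alpha_c=c_1\alpha_1+c_2\alpha_2+c_3\alpha_3$ is a
contact form for every $c\in S^2$. Casals and Presas~\cite{capr14} attach
loops to contact spheres by parallel transport. What we add is that the
connection is automatically fat in the sense of~\cite{lerm04}.

\begin{prop}
\label{prop:loop}
A contact sphere on a closed $3$-manifold $M$ gives rise to a positive loop
of contactomorphisms of $\ker\alpha_3$ with contractible orbits.
\end{prop}

\begin{proof}
The $\alpha_i$ form a coframe, so $\Lambda=e^t\alpha_c$ on
$S^2\times\R\times M$ is the Liouville form of $T^*M$ minus the zero
section. Thus $d\Lambda$ is symplectic, and so is its restriction to each
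fibre $\{c\}\times\R\times M$. The symplectic complement of the fibres is
$\partial_t$-invariant and annihilated by
$\Lambda=d\Lambda(\partial_t,\cdot)$. Parallel transport along it is
therefore globally defined and preserves the restriction of $\Lambda$ to the
fibres.

Transport the fibre over the north pole along the meridians. In polar
coordinates $(r,\theta)\in[0,\pi]\times S^1$ this pulls $\Lambda$ back to
$e^t\alpha_3+H\,d\theta$, where the function $H$ vanishes for $r=0$.
Non-degeneracy of $d\Lambda$ means $\partial_rH\neq0$ for $0<r<\pi$, so $H$
is nowhere zero for $r=\pi$. If $\psi_\theta$ denotes the transport to the
south pole, then $H|_{r=\pi}=\Lambda(\partial_\theta\psi_\theta)$. Hence
$\psi_0^{-1}\psi_\theta$ or its reverse is a positive loop. Letting $r$ run
back to $0$ contracts it through diffeomorphisms of~$M$.
\end{proof}

\section{Holomorphic sections}
\label{section:sections}
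Let $\hM\to M$ be a connected covering and $G$ a finite group of deck
transformations.

\begin{defn}
The pair $(\hM,G)$ is {\bf locally fillable} if each relatively compact,
invariant open subset of $\hM$ has an equivariant contact embedding into the
boundary $Y$ of a Liouville domain of dimension $\dim M+1$, on which $G$
acts preserving the Liouville form, and freely on~$Y$. We omit $G$ when it
is trivial.
\end{defn}

In this section and the next we assume that $(M,\xi)$ is not orderable and
that $(\hM,G)$ is locally fillable. We have no control over the fillings,
and the point of the estimates below is that they do not depend on them.

Fix $K$ and $A$ as in Lemma~\ref{lem:connection}, and give $S^2$ the round
metric. Fix also a {\bf cylindrical} almost complex structure $J$ on
$\R\times M$: it is $\partial_t$-invariant, sends $\partial_t$ to the Reeb
field, and restricts to a $d\alpha$-compatible structure on~$\xi$. Lengths
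are measured with
\[ dt^2+\alpha^2+d\alpha(\cdot,J\cdot)=e^{-t}\omega(\cdot,J\cdot).\]
We lift all these data to $\hM$. The letters $c,C$ denote positive constants
that depend only on $(M,\alpha,J,K,A)$ and may change from line to line.

Our construction involves parameters $T,H,D\geq3$, to be fixed below. Let
$B\subset\hM$ be open, connected, relatively compact and invariant, and write
$B^r$ for its $r$-neighbourhood. Embed $B^{D+5}$ into the boundary $Y$ of a
Liouville domain, and let $W$ be the completion of that domain. All the
following choices are made $G$-invariantly.

Choose a contact form $\alpha$ on $Y$ equal to the given one on $B^{D+4}$.
Then $W$ contains $(\R\times Y,e^t\alpha)$, and we set $t=-\infty$ on the
complement. Choose a compatible $J$ on $W$ that is cylindrical on
$\{t\geq-T-4\}$ and there equals the given one over $B^{D+4}$. Finally, take
a function $\chi\co W\to[0,1]$ with $|d\chi|\leq2$, supported in
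$(-T-3,\infty)\times B^{D+4}$ and equal to $1$ on
$[-T-1,\infty)\times B^{D+2}$. The connections $K^s=s\chi K$, $s\in[0,1]$,
are defined on all of $W$ and satisfy
\begin{equation}
\label{eqn:bounds}
|X_{K^s}|\leq C,\qquad |R_{K^s}|\leq Ce^t.
\end{equation}

A {\bf solution} is a pair $(s,u)$, where $u\co S^2\to W$ is a
null-homotopic map that satisfies Gromov's perturbed Cauchy--Riemann
equation~\cite{grom85}
\[ v_y=Jv_x,\qquad v=du-X_{K^s}.\]
We set $a=\max(t\circ u,-T-4)$ and call $h=\max a$ the {\bf height} of the
solution. Since $\Omega$ is exact, (\ref{eqn:graph}) and (\ref{eqn:bounds})
give the energy bound
\begin{equation}
\label{eqn:energy}
\int_{S^2}\omega(v_x,v_y)\,dx\wedge dy=-\int_{S^2}R_{K^s}(u)\leq Ce^h.
\end{equation}

The first estimate says that $a$ behaves like the logarithm of the modulus
of a polynomial of bounded degree.

\begin{lem}
\label{lem:discs}
For $0<\eta<1/10$ there is a constant $C_\eta$, depending only on $\eta$ and
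$(M,\alpha,J,K)$, such that every solution has the following properties.
\begin{itemize}
\item[(i)] We have $a\geq h-C_\eta$ outside finitely many disjoint closed
round discs whose radii add up to at most~$\eta$.
\item[(ii)] If $\Sigma$ is an open set contained in one of these discs, then
$\sup_\Sigma a\leq\max_{\partial\Sigma}a+C_\eta$.
\end{itemize}
\end{lem}

\begin{proof}
Write $X=X_{K^s}$. On $\{a>-T-4\}$ the equation $v_y=Jv_x$ implies
\begin{equation}
\label{eqn:star}
\alpha(v)=*dt(v).
\end{equation}
Hence $*da=u^*\alpha+b$ with $b=*dt(X)-\alpha(X)$. The $1$-form $b$ extends
by zero to $S^2$, and $|b|\leq C$. If $v^\xi$ denotes the $\xi$-component
of~$v$, then
\[ *u^*d\alpha\geq\tfrac12|v^\xi|^2-C|v^\xi|-C\geq-C.\]
Let $w$ be the solution of $d{*}dw=db$ with mean value zero. The gradient of
the Green function is integrable, so $\|w\|_\infty\leq C$. The continuous
function
\[ \tau=\max\bigl(a-w,\,-T-3+\|w\|_\infty\bigr)\]
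is constant on $\{a<-T-3\}$. It follows that $|\tau-a|\leq C$ and that
$\Delta\tau\geq-C$ on all of~$S^2$, in the sense of distributions. On a disc
of radius at most $1$ we can make $\tau$ subharmonic by adding a function
bounded by~$C$. The maximum principle then gives~(ii).

For (i) we use the argument of Cartan's lemma. The measure
$\mu=(\Delta\tau+C)/2\pi$ is non-negative, of mass $m_0=2C$, and
\[ \tau(z)=\tau_0+\int_{S^2}\log\sin\frac{d(z,z')}{2}\,d\mu(z') \]
for a constant $\tau_0\geq\max\tau$. Suppose that, for all $r$, the disc of
radius $r$ about $z$ has mass at most $5m_0r/\eta$. Then the integral is
bounded below in terms of $m_0$ and~$\eta$, so $a(z)>h-C_\eta$ for a
suitable~$C_\eta$. By Vitali's covering lemma, the remaining points are
covered by open discs of total radius at most~$\eta$. Finitely many of these
cover the compact set $\{a\leq h-C_\eta\}$. Take their closures, and
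repeatedly replace two intersecting discs by one that contains both and
whose radius is the sum of theirs.
\end{proof}

We fix $\eta$ so small that these discs cover at most half the area of~$A$,
and we set $H=C_\eta+5$.

\begin{lem}
\label{lem:diameter}
Given $T$, one can choose $D$, independently of $B$ and $W$, such that the
following holds for all solutions with $h\leq H+2$. If
$\Sigma\subset\{a\geq-T\}$ is connected and $u(\Sigma)$ contains a point
over $x_0\in B^1$, then $u(\Sigma)$ lies over the ball of radius $D$
about~$x_0$.
\end{lem}

\begin{proof}
The graph of $u$ is a closed holomorphic curve for the almost complex
structure on $S^2\times W$ that equals $J$ on $TW$ and is lifted from $S^2$
on the horizontal planes. Consider the region
\[ Z=S^2\times[-T-1,H+3]\times B^{D+2}\]
with the product metric. By (\ref{eqn:bounds}) and (\ref{eqn:energy}), the
part of the graph in $Z$ has area at most some $A_T$ independent of $D,B,W$.

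On $Z$ the almost complex structure and the metric are lifted from the
compact manifold $S^2\times[-T-1,H+3]\times M$, and they depend only on
$s\in[0,1]$. The monotonicity lemma~\cite{siko94} therefore yields
$\varepsilon_T\in(0,1/4)$ and $c_T>0$, independent of $D,B,W$, such that the
graph has area at least $c_T$ in each $\varepsilon_T$-ball in $Z$ centred on
it. Choose an integer $D>A_T/c_T$. If the projection of $u(\Sigma)$ left the
ball in question, it would contain points at distances $1,2,\ldots,D$
from~$x_0$. This would give $Dc_T\leq A_T$.
\end{proof}

From now on $D$ is chosen in this way. Positivity of the curvature enters
only in the next lemma.

\begin{lem}
\label{lem:none}
One can choose $T$, independently of $B$ and $W$, such that no solution with
$s=1$ and $h\leq H+2$ meets $[-1,1]\times\overline{B}$.
\end{lem}

\begin{proof}
Let $T>C_\eta+3$. Suppose that $u(z_0)\in[-1,1]\times\overline{B}$, and let
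$\Sigma$ be the component of $\{a>-T\}$ containing~$z_0$. Since $a=-T$ on
$\partial\Sigma$, part (ii) of Lemma~\ref{lem:discs} shows that $\Sigma$ is
not contained in one of the discs. The complement of the discs is connected,
and there $a\geq-1-C_\eta>-T+1$. So $\Sigma$ contains that whole complement.

By Lemma~\ref{lem:diameter} we have $K^1=K$ near $u(\Sigma)$. As
$\lambda(X_K)=K$, this implies $\tilde u^*(\lambda-K)=e^a\alpha(v)$
on~$\Sigma$. Let $\beta$ be a function that vanishes near $(-\infty,-T]$,
equals $1$ on $[-T+1,\infty)$, and has $0\leq\beta'\leq2$. Stokes's theorem
gives
\[ \int_\Sigma\beta(a)\,\tilde u^*\Omega=
-\int_\Sigma\beta'(a)\,e^a\,da\wedge\alpha(v).\]
By (\ref{eqn:graph}) the integrand on the left is non-negative, and it is at
least $ce^{-1-C_\eta}$ on half of~$A$. By (\ref{eqn:star}),
\[ *\bigl(da\wedge\alpha(v)\bigr)=|dt(v)|^2+\langle dt(X_K),dt(v)\rangle
\geq-C.\]
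We conclude that $ce^{-C_\eta}\leq Ce^{-T}$, which is false for large~$T$.
\end{proof}

\section{A sweep-out by small pieces}
\label{section:sweep}
For $s=0$ there is a constant solution through every point. By
Lemma~\ref{lem:none}, these solutions have to grow in height before $s$
reaches~$1$. We stop them at height about $H$ and look at their parts near
$t=0$.

\begin{prop}
\label{prop:sweep}
Let $(M,\xi)$ be closed, of dimension~$m$ and not orderable, and let
$(\hM,G)$ be locally fillable. Then there is a number $D_0$ with the
following property. For every open, connected, relatively compact and
invariant $B\subset\hM$ there are a compact $(m+1)$-manifold $\NN$, possibly
with boundary, on which $G$ acts freely, an oriented $(m+2)$-manifold $P$
with an orientation-preserving $G$-action, and equivariant maps
\[ \pi\co P\longrightarrow\NN,\qquad
F=(F_1,F_2)\co P\longrightarrow B\times S^2 \]
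such that
\begin{itemize}
\item[(i)] $F$ is proper and of degree $\pm1$;
\item[(ii)] every connected subset $\Sigma$ of a fibre of $\pi$ satisfies
\[ \operatorname{diam}F_1(\Sigma)<D_0,\qquad
\operatorname{diam}F_2(\Sigma)<1/2.\]
\end{itemize}
\end{prop}

\begin{proof}
Solutions with $h\leq H+2$ stay in a compact set and have bounded energy.
There are no non-constant holomorphic spheres in the exact manifold~$W$, so
these solutions form a $C^\infty$-compact set.

Add to $K^s$ a small $G$-invariant family of connections, supported in
$[-3,H+3]\times Y$ and vanishing for $s=0$. Let $\MM$ be the space of
solutions of the perturbed equation with $-2<h<H+2$. Each of them enters the
region where we may perturb. The action of $G$ is free on that region, and a
graph meets each fibre once, so invariance does not restrict the
perturbation along a small piece of the graph. The usual transversality
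argument \cite[Section~8.3]{mcsa12} therefore applies. For $s=0$ the
solutions are the constant maps, which are regular. For a generic
perturbation, $\MM$ is thus a canonically oriented manifold of dimension
$\dim W+1=m+2$, with boundary at $s=0,1$. The group $G$ acts on it freely
and preserves the orientation.

The compactness argument applies equally to the perturbed equation, and to
sequences of perturbations tending to zero. So we may assume that each
element of $\MM$ is as $C^0$-close as we like to an unperturbed solution
with $h\leq H+2$, and that the conclusion of Lemma~\ref{lem:none} holds
for~$\MM$.

Choose a smooth invariant function $h'$ on $\MM$ with $|h'-h|<1/2$, and a
regular value $H'$ of $h'$ and $h'|_{\partial\MM}$ with $|H'-H|<1/2$. Then
$\NN=\{h'=H'\}$ is a compact $(m+1)$-manifold. Put $Q=(-1,1)\times B$ and
consider
\[ \mathrm{ev}\co\NN\times S^2\longrightarrow W\times S^2,\qquad
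(s,u,z)\longmapsto(u(z),z).\]
The image of the boundary misses $Q\times S^2$. Indeed, for $s=0$ the maps
are constant at height greater than $H-1$, and for $s=1$ we have
Lemma~\ref{lem:none}.

For generic $(q,z)\in Q\times S^2$, the set
\[ \{(s,u)\in\MM\co u(z)=q,\ h'\leq H'\} \]
is a compact oriented $1$-manifold. Its boundary consists of the constant
solution at $s=0$ and the points of $\mathrm{ev}^{-1}(q,z)$. Hence
$\mathrm{ev}$ has degree $\pm1$ over $Q\times S^2$. For generic
$t_0\in(-1,1)$ we set
\[ P=\mathrm{ev}^{-1}\bigl(\{t_0\}\times B\times S^2\bigr).\]
Let $F$ be the restriction of $\mathrm{ev}$, and $\pi$ the projection
to~$\NN$. Then (i) holds.

A connected subset of a fibre of $\pi$ is a connected set
$\Sigma\subset u^{-1}(\{t_0\}\times B)$, where $(s,u)\in\NN$. A nearby
unperturbed solution has height at least $H-2=C_\eta+3$ and maps $\Sigma$
into $[-2,2]\times B^1$. So $\Sigma$ lies in one of the discs of
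Lemma~\ref{lem:discs}, which have diameter less than $1/5$.
Lemma~\ref{lem:diameter} gives the other half of~(ii), with $D_0=2D+1$.
\end{proof}

\section{Orderability}
\label{section:order}
Proposition~\ref{prop:sweep} says that a map of non-zero degree nearly
factors through a space of lower dimension. We exploit this by the argument
Gromov~\cite{grom83} uses to compare width and filling radius. Its first
step is the following standard lemma.

\begin{lem}
\label{lem:nerve}
Let $\pi$ be a continuous map from a compact metric space $P_0$ to a compact
$k$-dimensional polyhedron. Suppose that each component of each fibre lies
in a member of a family $\mathcal O$ of open sets. Then $P_0$ has a finite
open cover refining $\mathcal O$ whose nerve $\KK$ has dimension at
most~$k$, and $\pi$ factors through the map $\nu\co P_0\to\KK$ given by a
partition of unity.
\end{lem}

\begin{proof}
A component of a compact metric space is the intersection of the open and
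closed sets containing it. So each fibre is covered by finitely many {\em
disjoint} open sets, each contained in a member of~$\mathcal O$. These also
cover all nearby fibres. After subdividing the polyhedron, the preimage of
each open vertex star is therefore a finite disjoint union of such open
sets. Take all the non-empty ones as the cover, and the barycentric
coordinates of $\pi$ as the partition of unity.
\end{proof}

\begin{thm}
\label{thm:large}
Let $(M,\xi)$ be a closed contact $m$-manifold. Suppose that some locally
fillable covering $\hM$ admits a proper Lipschitz map $f$ of non-zero degree
to the universal cover $\tN$ of a closed aspherical $m$-manifold~$N$. Then
$(M,\xi)$ is orderable.

In particular, a closed aspherical contact manifold with locally fillable
universal cover is orderable.
\end{thm}

\begin{proof}
Since $\tN$ is contractible, the two projections $\tN\times\tN\to\tN$ are
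joined by a smooth $\pi_1(N)$-equivariant homotopy. This gives a {\em
preferred path} between any two points of~$\tN$. By compactness of $N$, the
diameter of that path is bounded in terms of the distance between its
endpoints.

Suppose that $(M,\xi)$ is not orderable, and let $D_0$ be given by
Proposition~\ref{prop:sweep} with $G$ trivial. Write $U_r\subset\tN$ for the
open ball of radius $r$ about a base point. The number $r$ will depend only
on $D_0$, $N$ and the Lipschitz constant of~$f$. Apply the proposition to a
set $B$ containing $f^{-1}(\overline{U}_{2r})$, and put
\[ \Phi=(f\circ F_1,F_2),\qquad
P_0=\Phi^{-1}\bigl(\overline{U}_{2r}\times S^2\bigr).\]
Then $P_0$ is compact, and $\Phi$ has non-zero degree over
$U_{2r}\times S^2$.

Use Lemma~\ref{lem:nerve}, with $\mathcal O$ the family of open sets
satisfying the two diameter bounds in~(ii), to obtain $\nu\co P_0\to\KK$
with $\dim\KK\leq m+1$. We define $\Psi\co\KK\to\tN\times S^2$ as follows.
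Order the vertices, and send each vertex to the $\Phi$-image of a point in
the corresponding open set. Extend the first component over the simplices by
successive coning along preferred paths. Extend the second by affine
interpolation in $\R^3$ and radial projection; this is possible because the
vertices of a simplex are sent within distance $1/2$ of a common point. The
image of $\Psi$ is a finite union of smooth images of cubes of dimension at
most $m+1$, so it has measure zero.

The second components of $\Phi$ and $\Psi\circ\nu$ are nowhere antipodal.
The distance between the first components is bounded in terms of $D_0$, $N$
and the Lipschitz constant. Hence we can choose $r$ in advance so that these
two maps are homotopic through tracks of diameter less than $r$ in~$\tN$.
During this homotopy the frontier of $\Phi^{-1}(U_{2r}\times S^2)$ stays
away from $U_r\times S^2$. So $\Psi\circ\nu$ has non-zero degree over
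$U_r\times S^2$ and must cover this set, a contradiction.
\end{proof}

In dimension three we use the following known facts. Recall that $\xi$ is
{\bf universally tight} if its lift to the universal cover $\tM$ is tight.
\begin{itemize}
\item[(a)] By geometrisation, each prime summand of a closed orientable
$3$-manifold is $S^1\times S^2$, a spherical space form, or aspherical with
universal cover~$\R^3$; see~\cite{afw15}. In particular, each compact subset
of $\tM$ lies in a ball with finitely many open balls removed.
\item[(b)] The tight contact structures on $S^3$, on $S^1\times S^2$, and on
a ball with given convex boundary are unique~\cite{elia92}. Capping off a
convex boundary sphere with a tight ball preserves tightness, and a tight
structure on a connected sum is a connected sum of tight
structures~\cite{coli97}. It follows that the summands of a universally
tight manifold are universally tight.
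\item[(c)] Tight structures on lens spaces are Stein fillable. The
universally tight ones are quotients of the standard $3$-sphere by cyclic
subgroups of $\mathrm{U}(2)$; see \cite{giro00,hond00}.
\end{itemize}

\begin{thm}
\label{thm:main}
A closed, universally tight contact $3$-manifold fails to be orderable if
and only if it is diffeomorphic to $S^3$ or to a connected sum of copies of
$S^1\times S^2$.
\end{thm}

\begin{proof}
By (b), the manifolds listed have only their standard tight structure, which
is not orderable by \cite{ekp06} and~\cite{hesh24}. Let $M$ be any other
closed, universally tight $3$-manifold.

Suppose first that $M$ has an aspherical summand~$N$. By (a) and (b), each
compact subset of $\tM$ has a contact embedding into the standard
$3$-sphere, so $\tM$ is locally fillable. The manifold $\tM$ is obtained
from a copy of $\tN$ by removing the lifts $b_j$ of a ball and attaching a
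piece $Q_j$ along each $\partial b_j$. Identify $\tN$ with $\R^3$, and let
$\rho_j$ be the outward radial ray from the centre of~$b_j$, parametrised by
arc length in the metric lifted from~$N$. On $\tN\setminus\bigcup b_j$ let
$f$ be an equivariant map of degree one to $\tN$ that collapses each
$\partial b_j$ to the centre of~$b_j$. On $Q_j$ set
\[ f(x)=\rho_j\bigl(\operatorname{dist}(x,\partial b_j)\bigr).\]
Any compact set meets only finitely many of the rays. So $f\co\tM\to\tN$ is
proper, Lipschitz and of degree one, and Theorem~\ref{thm:large} applies.

Otherwise $M$ is a connected sum of copies of $S^1\times S^2$ and of space
forms $S^3/\Gamma_i$, with $\Gamma_1$ non-trivial. Choose a subgroup
$G\subset\Gamma_1$ of prime order~$p$. Contractible positive loops lift to
coverings, so we may replace $M$ by the finite covering given by the
preimage of $G$ under $\pi_1(M)\to\prod\Gamma_i$. Finite subgroups of that
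preimage inject into~$G$. Hence now $M=L\# M'$, where $L=S^3/G$ and $M'$ is
a connected sum of lens spaces and copies of $S^1\times S^2$.

By (b) and (c) we may take the action of $G$ on the standard $S^3$ to be
unitary, and $M'$ has a Stein filling~$W'$. Let $\hM\to M$ be the
$G$-covering induced from $S^3\to L$. It bounds the Liouville domain
obtained by joining $p$ copies of $W'$ to the ball in $\C^2$, equivariantly,
by Weinstein $1$-handles. So $(\hM,G)$ is locally fillable.

If $M$ were not orderable, Proposition~\ref{prop:sweep} with $B=\hM$ would
give maps
\[ \pi\co P/G\longrightarrow\NN/G,\qquad F\co P/G\longrightarrow M\times S^2,\]
where $F$ is a map of degree $\pm1$ between closed oriented $5$-manifolds.
Let $\vartheta\in H^3(M;\Z_p)$ be the characteristic class of the covering
$\hM\to M$ defined by a generator of $H^3(BG;\Z_p)$. It is non-zero, because
the corresponding class on $L$ is non-zero and $M\to L$ has degree one. With
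$\sigma$ a generator of $H^2(S^2;\Z_p)$ we obtain
\[ F_1^*\vartheta\cup F_2^*\sigma\neq0.\]

On the other hand, Lemma~\ref{lem:nerve} factors $\pi$ through a complex
$\KK$ of dimension at most~$4$. As in the preceding proof, $F_2$ factors
through $\KK$ up to homotopy. The class $F_1^*\vartheta$ is a characteristic
class of the covering $P\to P/G$, which is pulled back from $\NN\to\NN/G$,
so it too comes from~$\KK$. The cup product therefore comes from
$H^5(\KK;\Z_p)=0$, a contradiction.
\end{proof}

\section{Universally tight contact spheres}
\label{section:spheres}
The contact structures in a contact sphere on a closed manifold are all
isotopic, by Gray stability. We call the contact sphere {\bf universally
tight} if they are. The taut contact spheres on the left-quotients of
$\SU(2)$ have this property. So does the example
\[ \alpha_i=x_i\,d\theta+x_j\,dx_k-x_k\,dx_j,\qquad (i,j,k)\ \mbox{cyclic},\]
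on $S^1\times S^2$ from~\cite{gego08}.

\begin{thm}
\label{thm:spheres}
If a closed $3$-manifold $M$ carries a universally tight contact sphere,
then each non-hyperbolic prime summand of $M$ is $S^1\times S^2$ or a
left-quotient of $\SU(2)$.
\end{thm}

\begin{rem}
The loop in Proposition~\ref{prop:loop} is contracted through
diffeomorphisms, not through contactomorphisms, so Theorem~\ref{thm:main}
does not apply to it. The argument below uses an incompressible torus
instead. We do not know whether hyperbolic summands can occur.
\end{rem}

We use the theorem of Colin--Ferrand--Pushkar and Chernov--Nemirovski
\cite{cfp17,chne10} that the zero section of the $1$-jet space $J^1S^1$ does
not lie in any positive loop of Legendrian embeddings. We also need the next
lemma, whose proof is deferred to the appendix.

\begin{lem}
\label{lem:torus}
Let $S$ be a tight solid torus with convex boundary and with a Legendrian
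core~$\gamma$. If the dividing curves of $\partial S$ are parallel to the
longitude given by the contact framing of~$\gamma$, then $S$ has a contact
embedding into $J^1S^1$ that sends $\gamma$ to the zero section.
\end{lem}

\begin{proof}[Proof of Theorem~\ref{thm:spheres}]
Suppose that $N$ is an aspherical, non-hyperbolic summand. By
geometrisation, a finite covering of $N$ contains an incompressible torus.
Make this torus convex, and Legendrian realise a curve $\gamma$ on it that
is parallel to the dividing set and avoids the connected sum balls. This
curve is essential, and its contact framing is the framing given by the
torus.

The covering of $N$ associated with the torus is
$T^2\times\R$~\cite{simo76}. So the covering associated with the cyclic
group $\langle\gamma\rangle$ can be written as $V_N=S^1\times\R^2$, in such
a way that each $\gamma_j=S^1\times\{(j,0)\}$, $j\in\Z$, is Legendrian with
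the product framing as its contact framing. By (b), $V_N$ is tight.

Let $V$ be the covering of $M$ associated with $\langle\gamma\rangle$. It is
obtained from $V_N$ by replacing balls with simply connected pieces. By (a)
and (b), each compact subset of $V$ has a contact embedding into $V_N$ that
is the identity outside those pieces. The loop of
Proposition~\ref{prop:loop} has contractible orbits, so it lifts to a loop
on~$V$. Applying it to $\gamma_0$, we obtain a positive loop of Legendrian
embeddings in a compact subset of~$V$, and hence in~$V_N$.

For large $j\in\Z$ this loop lies in the interior of the solid torus
$S\subset V_N$ of radius~$j$. The curve $\gamma_j\subset\partial S$ has
twisting zero relative to $\partial S$. We can therefore make $\partial S$
convex by a small perturbation fixing~$\gamma_j$, and the dividing set is
then disjoint from~$\gamma_j$; see \cite[Section~3]{hond00}. By tightness
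the dividing curves are essential, hence parallel to~$\gamma_j$. Now
Lemma~\ref{lem:torus} contradicts the theorem just quoted.

It remains to consider a summand $S^3/\Gamma$ with $\Gamma\subset\SO(4)$,
oriented by its contact structure. The forms $\alpha_1,\alpha_2$ trivialise
$\ker\alpha_3$, so this contact structure has Euler class zero. The same
holds on $S^3/\Gamma'$ for every cyclic subgroup $\Gamma'\subset\Gamma$.
By~(c), that lens space is contactomorphic to the quotient of the standard
sphere by a cyclic group $\Gamma''\subset\mathrm{U}(2)$. The contact
structure of this quotient is the line bundle associated with the character
$\det$ of~$\Gamma''$, so its triviality forces $\Gamma''\subset\SU(2)$. By
the classification of oriented lens spaces, $\Gamma'$ and $\Gamma''$ are
conjugate in $\SO(4)$. Since $\SU(2)$ is normal in $\SO(4)$, we get
$\Gamma'\subset\SU(2)$. Hence $\Gamma\subset\SU(2)$.
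\end{proof}

\section*{Appendix}
We derive Lemma~\ref{lem:torus} from Honda's description of non-rotative
layers \cite[Section~5]{hond00}. According to it, a tight, minimally
twisting $T^2\times I$ whose convex boundary tori have the same dividing
slope is isotopic to a structure invariant under the circle action in the
direction of the dividing curves. Such a structure is determined by the
dividing set of an annulus transverse to the action. Every system of
disjoint arcs with the given endpoints occurs in this way, provided at least
two arcs cross the annulus.

Let $U\subset S$ be a standard neighbourhood of~$\gamma$. The boundary tori
of the layer $S\setminus\operatorname{int}U$ have the same slope. The layer
is minimally twisting, for otherwise it would contain convex tori of all
slopes, and one of meridional slope would yield an overtwisted disc. So we
may assume that $S$ is the product of $S^1$ with a disc, with an
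$S^1$-invariant contact structure. The dividing set of the disc consists of
$k\geq1$ arcs, one of which passes through~$U$. It has no closed components,
by tightness.

If $k>1$, there are two adjacent endpoints on the boundary of the disc that
belong to different arcs. Attach an invariant layer whose dividing set joins
these two endpoints and continues all the others straight across. This
lowers $k$ by one and creates no closed curve. Repeating this, we embed $S$
into a solid torus $S'$ with $k=1$. The dividing set of the annulus in
$S'\setminus\operatorname{int}U$ then consists of just two crossing arcs. So
this layer is contactomorphic to an $I$-invariant collar of $\partial U$,
and $S'$ is itself a standard neighbourhood of~$\gamma$. As such it is
contactomorphic to a neighbourhood of the zero section in $J^1S^1$.\qed

\end{document}
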